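# Large-scale limit of weakly nonlinear waves in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak universality of the renormalised cubic wave equation in three space dimensions. The microscopic model is a local wave equation with Gaussian data of amplitude one and an arbitrary smooth odd nonlinearity of polynomial growth. The limit may have any negative regularity above $-\frac12$. In this range the covariance of the free wave stays bounded near the light cone, away from its tip, and we use this fact to reduce all stochastic estimates to power counting in physical space.

## 1 Introduction

### 1.1 Weak universality for wave equations

Weak universality is the assertion that a singular equation, defined only through renormalisation, describes the large scales of a whole family of well-defined models. For three-dimensional waves with the symmetry $u\mapsto -u$, the candidate is
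$$\Box u+\lambda\,{:}u^3{:}=0,\qquad \Box=\partial_t^2-\Delta ,\tag{1.1}$$
where $u$ is a random distribution and ${:}u^3{:}$ is its renormalised cube. The models expected to rescale to (1.1) share the following properties:

- The linear dynamics is given by the wave equation.
- The field is random, with long-range correlations.
- The interaction is weak, local and odd, and its linear part is tuned to a critical value.

For parabolic equations, such statements are well understood. Polynomial interactions were treated in [HQ18] for the KPZ equation and in [HX18] for $\Phi^4_3$, and general interactions in [HX19, FG19]. In these works the microscopic field has size one, so the limiting coupling depends on the whole nonlinearity.

Much less is known for waves. The two-dimensional results of [GKO18, OT20] concern a small microscopic field, for which only the Taylor expansion of the nonlinearity at zero matters. See also [GKO24] for the quadratic equation in three dimensions. Fields of size one were considered by Sun, Tzvetkov and Xu [STX22], with $-\Delta$ replaced by $(-\Delta)^\alpha$ on $\mathbf T^2$ and $\alpha>\frac89$. Liu, Tzvetkov and Wang [LTW23] treated a fractional model on $\mathbf T^3$ with $\alpha>\frac98$. Both works take a polynomial interaction, truncate it in frequency, and use an invariant Gibbs measure.

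The equation (1.1) itself is known to make sense at considerably lower regularity. If the free wave has regularity just below $-\sigma$, solutions on the torus were constructed for $\sigma<\frac14$ in [OPT22], for $\sigma<\frac12$ with stochastic forcing in [OWZ22], and for Gibbs data, where $\sigma=\frac12$, in [BDNY24]. To our knowledge, it has remained open whether (1.1) is universal for fields of size one, for any $\sigma>0$. We prove that it is, for every $\sigma\in(0,\frac12)$.

### 1.2 Main result

Fix $\sigma\in(0,\frac12)$. Let $z$ solve $\Box z=0$ on $\mathbf R^{1+3}$, where $z(0)$ and $\partial_tz(0)$ are independent centred Gaussian fields with covariances $|x|^{-2\sigma}$ and $-\Delta|x|^{-2\sigma}$. The field $z$ is stationary in space and time.

**Assumption 1.1.** The microscopic initial data are those of $\rho*z$. Here $\rho\in C_c^\infty(\mathbf R^3)$ has integral one, and the convolution is in space.

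Let $\mu$ be the one-point law of $\rho*z$.

**Assumption 1.2.** The function $F:\mathbf R\to\mathbf R$ is smooth and odd, each of its derivatives grows at most polynomially, and $\int F'\,d\mu=0$.

The last condition is the critical tuning. It can always be arranged by subtracting a linear function. We set
$$\lambda=\frac16\int F'''\,d\mu .\tag{1.2}$$

The microscopic model is
$$\Box\phi+\varepsilon^{2-2\sigma}F(\phi)=0 .$$
Let $\rho_\varepsilon=\varepsilon^{-3}\rho(\cdot/\varepsilon)$ and $z_\varepsilon=\rho_\varepsilon*z$. Since $z$ is self-similar, $\varepsilon^{-\sigma}\phi(t/\varepsilon,x/\varepsilon)$ has the law of the solution to
$$\Box u_\varepsilon+\varepsilon^{-3\sigma}F(\varepsilon^\sigma u_\varepsilon)=0,\qquad (u_\varepsilon,\partial_tu_\varepsilon)(0)=(z_\varepsilon,\partial_tz_\varepsilon)(0).\tag{1.3}$$
By finite speed of propagation we may work in a backward cone. Fix any $L>0$ and let
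$$D=\{(t,x):t\ge0,\ t+|x|\le L\},\qquad D_T=D\cap\{t\le T\}.$$

**Theorem 1.3.** *There are a random time $T_*\in(0,L]$ and a random function $v$, determined by $z$, $\lambda$ and $L$, with the following property. Let $\rho$ and $F$ satisfy Assumptions 1.1 and 1.2 and (1.2), and let $T\in(0,T_*)$ be a random time. Then, with probability tending to one as $\varepsilon\to0$, equation (1.3) has a smooth solution on $D_T$, and*
$$\|u_\varepsilon-z_\varepsilon-v\|_{L^4(D_T)}\to0\qquad\text{in probability.}$$
*The limit $u=z+v$ solves (1.1) in the sense of Section 3.2, and $T_*$ is its maximal time of existence in $D$.*

**Remark 1.4.** If $F$ is $\lambda$ times the third Hermite polynomial of $\mu$, then (1.3) reads $\Box u_\varepsilon+\lambda(u_\varepsilon^3-3\mathbf E[z_\varepsilon^2]\,u_\varepsilon)=0$. Hence $u$ is the usual Wick-renormalised solution.

**Remark 1.5.** No sign condition is imposed, and $F$ may be energy-supercritical, so the existence of $u_\varepsilon$ is part of the claim. For example, if $\mu$ has variance one, then $F(\phi)=\phi^7-105\phi$ gives $\lambda=105$, although $F'''(0)=0$. The theorem also holds for a damped equation with stochastic forcing; see Remark 5.4.

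### 1.3 Possible generalisations

Two natural questions are not answered here.

1. **The endpoint.** We do not treat $\sigma=\frac12$, which is the regularity of the hyperbolic $\Phi^4_3$ model. There the power counting of Lemma 4.4 diverges logarithmically, and a further counterterm is needed already for the cubic equation [BDNY24].

2. **Global solutions.** The theorem holds up to the existence time of the limit. We do not decide whether the limit is global when $\lambda>0$.

### 1.4 Notations

Points of space-time are denoted by $a,b$, with the Euclidean distance. Functions on $D$ are extended by zero. We fix the exponents
$$\kappa=\min\Big\{\sigma,\frac{1-2\sigma}6\Big\},\qquad \beta=2\sigma+3\kappa,\qquad \delta=\frac{\kappa}{1000},$$
so that $\beta\le1-3\kappa$.

Let $\chi:\mathbf R^3\to[0,1]$ be smooth and radial, equal to one for $|\xi|\le1$ and to zero for $|\xi|\ge2$. For dyadic $K\ge1$, let $P_{\le K}$ be the spatial multiplier $\chi(\xi/K)$. Set $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$.

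Implicit constants may depend on $\sigma,\rho,F,L$ and on the order of the moment considered. They do not depend on $\varepsilon\in(0,1]$, on frequencies or on positions.

### 1.5 Organisation of the article

Section 2 describes the proof. Section 3 solves an abstract remainder equation, and Section 4 collects bounds on kernels and integrals. In Section 5 we prove Theorem 1.3, using a correlation bound whose proof is deferred to Section 6.

## 2 Strategy

For $g$ supported in $\{0\le t\le L\}$, let $\mathcal Ig$ be the retarded solution of $\Box w=g$, multiplied by a fixed smooth time cutoff equal to one on $[0,L]$. For $a=(t,x)\in D$, Kirchhoff's formula gives
$$\mathcal Ig(a)=\int_{|x-x'|\le t}g(t-|x-x'|,x')\,\frac{dx'}{4\pi|x-x'|}=:\int g\,dG_a .$$
The measure $G_a$ is positive and supported in $D$. For every ball $B_r$ of radius $r$,
$$G_a(B_r)\lesssim r^2,\qquad G_a\big(B_r\cap\{b:|b-a|>r'\}\big)\lesssim r^3/r'.\tag{2.1}$$

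Let $Z_\varepsilon=\varepsilon^\sigma z_\varepsilon$, which has one-point law $\mu$. On $D$ define
$$W^3_\varepsilon=\varepsilon^{-3\sigma}F(Z_\varepsilon),\quad W^2_\varepsilon=\tfrac13\varepsilon^{-2\sigma}F'(Z_\varepsilon),\quad W^1_\varepsilon=\tfrac16\varepsilon^{-\sigma}F''(Z_\varepsilon),\quad \Lambda_\varepsilon=\mathcal IW^3_\varepsilon .$$
By Assumption 1.2, the chaos expansion of $W^m_\varepsilon$ starts with $\bar W^m_\varepsilon=\lambda\,{:}z_\varepsilon^m{:}$. It continues with the orders $m+2,m+4,\dots$

As in [OPT22, OWZ22], we write $u_\varepsilon=z_\varepsilon-\Lambda_\varepsilon+y$. Taylor's formula turns (1.3) into
$$y=-\mathcal I\big(\tau_1^\varepsilon+\tau_2^\varepsilon y+\tau_3^\varepsilon y^2+R_\varepsilon(y-\Lambda_\varepsilon)\big),\tag{2.2}$$
where
$$\tau_1^\varepsilon=3W^1_\varepsilon\Lambda_\varepsilon^2-3W^2_\varepsilon\Lambda_\varepsilon,\qquad \tau_2^\varepsilon=3W^2_\varepsilon-6W^1_\varepsilon\Lambda_\varepsilon,\qquad \tau_3^\varepsilon=3W^1_\varepsilon,$$
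$$R_\varepsilon(v)=\frac{v^3}2\int_0^1(1-\theta)^2F'''(Z_\varepsilon+\theta\varepsilon^\sigma v)\,d\theta .$$

There are two difficulties.

The first is that $\tau_1^\varepsilon$ and $\tau_2^\varepsilon$ can only be controlled through dispersive smoothing. For polynomials this smoothing is obtained in Fourier space, by counting estimates and random tensor bounds [Bri24, DNY22, OWZ22]. Those arguments treat one chaos at a time, and here infinitely many are present.

We work in physical space instead. The covariance of $z$ is $O(|a-b|^{-2\sigma})$ even for null separations, while $G_a$ is spread over a three-dimensional set. Power counting therefore gives the smoothing, up to a small loss. The loss is recovered from a polynomial rate of convergence in $\varepsilon$. The positivity of $G_a$ was exploited for wave equations with function-valued solutions in [DS09].

The power counting needs a pointwise bound on correlations of nonlinear functions of a Gaussian field, comparable to the bound for Wick polynomials. The use of such bounds in weak universality is due to Hairer and Xu [HX19]. Section 6 gives the version required here, with a different proof.

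The second difficulty is that $R_\varepsilon$ may be supercritical. We cut it off slightly above the height $\varepsilon^{-\sigma}$ and solve the resulting equation. Trace estimates on light cones then show that the cutoff is never reached.

## 3 Function spaces and the abstract equation

### 3.1 The spaces

Let $X^{s,b}$ be the space with norm
$$\|w\|_{s,b}=\big\|\langle\xi\rangle^s\langle|\omega|-|\xi|\rangle^b\,\widehat w(\omega,\xi)\big\|_{L^2}.$$
We set
$$\mathcal X=X^{\frac12-\delta,\frac12-\delta},\qquad \mathcal Y=X^{\frac12+\delta,\frac12+\delta},\qquad \frac1p=\frac14+\frac{5\delta}8,\qquad\frac1q=\frac14-\frac\delta4 ,$$
and denote the dual of $\mathcal X$ by $\mathcal X'$. For a time interval $I$, the symbol $\mathbf 1_I$ denotes the sharp time cutoff.

**Proposition 3.1.**

(a) *If $g$ is supported in $\{0\le t\le L\}$, then $\|\mathcal Ig\|_{\mathcal Y}\lesssim\|g\|_{\mathcal X'}$.*

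(b) *Multiplication by $\mathbf 1_I$ is bounded on $\mathcal X$ and $\mathcal X'$, uniformly in $I$.*

(c) *One has $\mathcal Y\subset L^q\cap C_bH^{\frac12+\delta}$ and $\mathcal X\subset L^2\cap L^p$.*

(d) *The embedding $L^2(D)\subset\mathcal X'$ is compact.*

*Proof.* For $b\ge0$, the space $X^{s,b}$ is the sum of the two spaces $e^{\pm it|\nabla|}H^b_tH^s_x$. Part (a) is then the standard Duhamel estimate [Tao06, Section 2.6]. Frequencies $|\xi|\le1$ are harmless because $\sin(t|\xi|)/|\xi|$ is smooth. Part (b) holds because sharp cutoffs are bounded on $H^b(\mathbf R)$ for $|b|<\frac12$.

For $4\le r<\infty$, the Strichartz estimate [Str77, Tao06] reads
$$\|e^{it|\nabla|}h\|_{L^r(\mathbf R^{1+3})}\lesssim\|h\|_{H^{3/2-4/r}}.$$
It gives $X^{\frac32-\frac4r,b}\subset L^r$ for every $b>\frac12$. Taking $r=q$ yields $\mathcal Y\subset L^q$, and continuity in time follows from $b>\frac12$. Interpolating the case $r=4$ with $X^{0,0}=L^2$, with weight $5\delta/2$ on the latter, yields $\mathcal X\subset L^p$.

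Finally, (d) holds because the weight defining $\mathcal X'$ vanishes at infinity. ∎

Since $\frac3q+\frac1p+\frac\delta8=1$, Hölder's inequality gives, for $\mathfrak m$ supported in $D$,
$$\|\mathbf 1_I\,\mathfrak m\,v_1v_2v_3\|_{\mathcal X'}\lesssim|I|^{\delta/16}\,\|\mathfrak m\|_{L^{16/\delta}}\prod_{i=1}^3\|v_i\|_{L^q}.\tag{3.1}$$

For $\tau\in L^\infty(D)$ and $j=1,2,3$, let
$$\|\tau\|_{(j)}=\sup\Big\{\Big|\int\tau\,w_1\cdots w_j\Big|:\ \|w_i\|_{\mathcal X}\le1\Big\}.$$
Then
$$\|\tau\|_{(1)}\lesssim\|\tau\|_{(2)}\lesssim\|\tau\|_{(3)}\lesssim\|\tau\|_{L^{10}}.$$
For the first two bounds, take one of the $w_i$ equal to one on $D$. The last follows from $\mathcal X\subset L^{10/3}$.

Let $\mathcal M_j$ be the closure of $L^\infty(D)$ in the space of bounded $j$-linear forms on $\mathcal X$. For $\tau\in\mathcal M_j$ and $y\in\mathcal X$, the product $\tau y^{j-1}$ is a well-defined element of $\mathcal X'$. Density and Proposition 3.1(b) give two further properties:

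- The element $\mathbf 1_I\tau y^{j-1}$ depends on $y$ only through $\mathbf 1_Iy$.
- One has $\|\mathbf 1_I\tau\|_{(j)}\to0$ as $|I|\to0$, uniformly over $\tau$ in any compact subset of $\mathcal M_j$.

### 3.2 Abstract equation

A *datum* is an element
$$\Xi=(\tau_1,\tau_2,\tau_3,\Lambda)\in\mathcal M:=\mathcal M_1\times\mathcal M_2\times\mathcal M_3\times L^q(D).$$
We call $y\in\mathcal Y$ a solution on $[0,T]$ if
$$y=-\mathcal I\big(\mathbf 1_{[0,T]}\mathcal N(y)\big),\qquad\mathcal N(y)=\tau_1+\tau_2y+\tau_3y^2+\lambda\mathbf 1_D(y-\Lambda)^3.\tag{3.2}$$
By a solution of (1.1) we mean $u=z-\Lambda+y$, where $y$ solves (3.2) with the random datum of Theorem 5.2.

Consider now measurable functions $R_n:D\times\mathbf R\to\mathbf R$, acting on functions by substitution. We call the sequence $(R_n)$ *admissible* if two conditions hold. First, $R_n(v)\to\lambda v^3$ in $\mathcal X'$ for every $v\in L^q(D)$. Second,
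$$\|\mathbf 1_I(R_n(v)-R_n(v'))\|_{\mathcal X'}\le C|I|^{\delta/16}\|v-v'\|_{L^q},\tag{3.3}$$
uniformly in $n$ and over $v,v'$ in any bounded subset of $L^q(D)$.

**Theorem 3.2.** *For every datum, (3.2) has a solution on $[0,T]$ for some $T>0$. It has at most one solution for each $T\le L$.*

*Suppose that $y$ is a solution on $[0,T]$, that $\Xi_n\to\Xi$ in $\mathcal M$, and that $(R_n)$ is admissible. Let $\mathcal N_n$ be defined as $\mathcal N$, with $\Xi_n$ in place of $\Xi$ and $R_n(v)$ in place of $\lambda v^3$. Then, for large $n$, the equation with $\mathcal N_n$ has a solution $y_n$ on $[0,T]$, and $y_n\to y$ in $\mathcal Y$.*

*Proof.* The data $\Xi_n$ and $\Xi$ form a compact set. Hence, for every ball of $\mathcal Y$, there is a function $\varpi$ with $\varpi(0+)=0$ such that
$$\|\mathbf 1_I(\mathcal N_n(w)-\mathcal N_n(w'))\|_{\mathcal X'}\le\varpi(|I|)\,\|w-w'\|_{\mathcal Y}\tag{3.4}$$
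for all $n$ and all $w,w'$ in the ball. The same bound holds for $\mathcal N$.

We take $g=\mathbf 1_{[0,T]}\mathcal N(y)$ as the unknown. Since $\|\mathbf 1_{[0,T]}\mathcal N(0)\|_{\mathcal X'}\to0$ as $T\to0$, the map $g\mapsto\mathbf 1_{[0,T]}\mathcal N(-\mathcal Ig)$ is a contraction of the unit ball for small $T$. This gives existence. Uniqueness follows from (3.4) and the causality of $\mathcal I$, applied on successive short intervals.

For the last claim, use (3.4) on the ball containing all $y-\mathcal Ih$ with $\|h\|_{\mathcal X'}\le2$. Divide $[0,T]$ into consecutive intervals $I_1,\dots,I_J$ with $\varpi(|I_j|)\|\mathcal I\|\le\frac12$. We seek $g_n=g+h_1+\dots+h_J$ with $h_j$ supported in $I_j$. By causality, the equations to be solved are
$$h_j=\mathbf 1_{I_j}\big[\mathcal N_n\big(y-\mathcal I(h_1+\dots+h_j)\big)-\mathcal N(y)\big].$$

Suppose that $h_1,\dots,h_{j-1}$ have been found and tend to zero as $n\to\infty$. For large $n$, the right-hand side is $\frac12$-Lipschitz in $h_j$ on the unit ball. Its value at $h_j=0$ tends to zero, because $\mathcal N_n(y)\to\mathcal N(y)$. It therefore has a fixed point $h_j$, and $h_j\to0$. Induction on $j$ completes the proof. ∎

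## 4 Preliminary bounds

### 4.1 Bounds on the free field

**Lemma 4.1.** *Let $\varepsilon\le\eta\le1$, let $\zeta\in\{z_\varepsilon,z_\eta\}$, and write $d=|a-b|$. Then*
$$|\mathbf E\,z_\varepsilon(a)z_\varepsilon(b)|\lesssim(d+\varepsilon)^{-2\sigma},\qquad |\mathbf E\,(z_\varepsilon-z_\eta)(a)\,\zeta(b)|\lesssim d^{-2\sigma}\,(1\wedge\eta/d)^{2\kappa}.$$
*The fields $z_\varepsilon$ and $z_\eta$ may be built from different mollifiers.*

*Proof.* The covariance $C$ of $z$ is the radial solution of the wave equation with data $(|x|^{-2\sigma},0)$. With $r=|x|$ and $h(s)=\operatorname{sgn}(s)|s|^{1-2\sigma}$, this gives
$$C(t,x)=\frac{h(r+t)+h(r-t)}{2r}=\frac{1-2\sigma}{2r}\int_{t-r}^{t+r}|s|^{-2\sigma}\,ds .$$
This function is homogeneous of degree $-2\sigma$. It is locally Hölder continuous of order $1-2\sigma$ away from the origin: use the first expression for $r>0$ and the second near $r=0$. Consequently, for $|a'-a|\le|a|/2$,
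$$|C(a)|\lesssim|a|^{-2\sigma},\qquad|C(a')-C(a)|\lesssim|a'-a|^{2\kappa}|a|^{-2\sigma-2\kappa}.\tag{4.1}$$

Each mollified covariance is the spatial convolution of $C$ with a function of integral one. If $\theta$ is the larger of the two scales involved, this function is $O(\theta^{-3})$ and is supported in a ball of radius $O(\theta)$. By (4.1), the convolution is $O((d+\theta)^{-2\sigma})$, and it differs from $C$ by $O(d^{-2\sigma}(1\wedge\theta/d)^{2\kappa})$. Both bounds follow. ∎

### 4.2 Kernels and traces

Let $Q_K$ be the nonnegative Fourier multiplier
$$\chi(\xi/2K)\sum_\pm\langle\omega\pm|\xi|\rangle^{-1-2\delta},$$
and use the same symbol for its kernel. Any $w$ with spatial frequencies in $\{|\xi|\le2K\}$ can be written as
$$w=Q_K^{1/2}\tilde w,\qquad\|\tilde w\|_{L^2}\lesssim\|w\|_{0,\frac12+\delta}.\tag{4.2}$$

The kernel $Q_K$ is a bounded continuous function of $t$, multiplied by the radial wave with data $(K^3\varphi(Kr),0)$, where $\varphi$ is an even Schwartz function. That wave equals $(H(r+t)+H(r-t))/2r$, with $H(s)=K^3s\,\varphi(Ks)$. Hence
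$$|Q_K|\lesssim K^3,\qquad \frac{|Q_K(t,x)|}K\lesssim\frac1{|x|}\sum_\pm\frac K{\langle K(|x|\pm t)\rangle^2}.\tag{4.3}$$
Integrating the second bound first in $t$, we find for every ball $B_r$ that
$$\int_{B_r}|Q_K|\lesssim Kr^2.\tag{4.4}$$

**Lemma 4.2.** *For $y\in\mathcal Y$ and $a\in D$, one has $\|P_Ky\|_{L^{2+\delta}(G_a)}\lesssim K^{-\delta/4}\|y\|_{\mathcal Y}$. In particular,*
$$\|\mathcal I(\mathbf 1_D|y|^{2+\delta})\|_{L^\infty(D)}\lesssim\|y\|_{\mathcal Y}^{2+\delta}.$$

*Proof.* Let $\|y\|_{\mathcal Y}=1$, and let $h$ be a time slice of $P_Ky$. Then $\|h\|_{L^2}\lesssim K^{-\frac12-\delta}$ and $\|h\|_{L^\infty}\lesssim K$.

Frequency localisation also gives $|h|^2\lesssim|h|^2*K^3\langle K\cdot\rangle^{-10}$. The integral of $|h|^2$ over a sphere of radius $r$ is therefore $O\big(K^{-1-2\delta}(K\wedge r^2K^3)\big)$. Thus
$$\int|P_Ky|^{2+\delta}\,dG_a\lesssim K^{-1-\delta}\int_0^L(K\wedge r^2K^3)\,\frac{dr}r\lesssim K^{-\delta}\log(2K).$$
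This proves the first bound, and the second follows by summing over $K$. ∎

### 4.3 Integration over clusters

We use the classical decomposition into Hepp sectors; compare [HQ18, Appendix A].

Given distinct points $a_1,\dots,a_n$ and an integer $k\ge0$, join two indices when their points are at distance at most $2^{-k}$. Let $\mathcal C_k$ be the partition into connected components, which we call the *clusters at level $k$*. These partitions refine as $k$ grows, and a cluster at level $k$ has diameter at most $n2^{-k}$. A refining sequence of partitions changes fewer than $n$ times. The number of such sequences of length $N$ is therefore polynomial in $N$.

Throughout, we write
$$r_i=1\wedge\min_{j\ne i}|a_i-a_j| .$$

**Lemma 4.3.** *Let $\nu_i(da_i\,|\,a_1,\dots,a_{i-1})$ be positive kernels that give mass $O((1\wedge r)^d)$ to every ball of radius $r$. If $0<2\gamma<d$, then*
$$\int\prod_{i=1}^nr_i^{-\gamma}\,d\nu_n\cdots d\nu_1\lesssim1 .$$

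*Proof.* Fix the sequence $(\mathcal C_k)$. Let $k_i$ be the number of levels at which $i$ shares a cluster with a smaller index, and set
$$N=\sum_ik_i=\sum_k\sum_{S\in\mathcal C_k}(|S|-1).$$
If $k_i\ge1$, then $a_i$ lies within $O(2^{-k_i})$ of an earlier point. The configurations with this sequence therefore have mass $O(2^{-dN})$.

Since $|S|\le2(|S|-1)$ for $|S|\ge2$, the integrand is $O(2^{2\gamma N})$. There are only polynomially many sequences for each $N$, so the sum converges. ∎

Now give each point a weight $m_i\in\{1,2,3\}$. Write $m(S)=\sum_{i\in S}m_i$, and define
$$\Omega=\prod_{k\ge0}\ \prod_{S\in\mathcal C_k,\ |S|\ge2}2^{\beta\lfloor m(S)/2\rfloor}.\tag{4.5}$$
Adding a point can only increase $\Omega$.

**Lemma 4.4.** *Let $a_1,\dots,a_n\in D$ be distinct points, called roots, with weights $m_i\in\{1,2\}$. Let $b_1,\dots,b_l$ be further points of weight $3$, called leaves. Suppose that leaf $j$ is attached to the root $\pi(j)$. Then*
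$$\int\Omega(a,b)\prod_{j=1}^lG_{a_{\pi(j)}}(db_j)\lesssim\prod_{i=1}^nr_i^{-\beta m_i/2},$$
*where $r_i$ is computed among the roots only.*

*Proof.* Fix the sequence $(\mathcal C_k)$ for all $n+l$ points. Let $k_j$ be the number of levels at which leaf $j$ shares a cluster with a root or an earlier leaf. Let $k_j'\le k_j$ be the number of levels at which it shares a cluster with its own root.

Given the earlier leaves, $b_j$ lies in a bounded number of balls of radius $O(2^{-k_j})$. It is also at distance more than $2^{-k'_j}$ from its root. By (2.1), integrating it yields a factor $O(2^{-3k_j+k_j'})$.

Distribute these factors over the clusters. A cluster with $\ell$ leaves receives $2^{-3(\ell-1)}$ if it contains no root, and at most $2^{-2\ell}$ otherwise. Combining this with (4.5), a cluster $S$ with $|S|\ge2$ contributes at most $2^{e(S)}$, where $e(S)$ is bounded as follows.

1. If $S$ contains no root, then $\ell\ge2$ and $\lfloor3\ell/2\rfloor\le3(\ell-1)$. Hence $e(S)\le-(1-\beta)$.
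2. If $S$ contains one root, then $\ell\ge1$ and $\lfloor(2+3\ell)/2\rfloor\le2\ell$. Again $e(S)\le-(1-\beta)$.
3. If $S$ contains at least two roots, of total weight $m'$, then $e(S)\le\beta m'/2-\ell/2$.

A root $i$ occurs in the third case only at levels with $r_i\le(n+l)2^{-k}$. The terms $\beta m'/2$ therefore produce at most a constant times $\prod_ir_i^{-\beta m_i/2}$.

Let $N$ be the number of levels at which some leaf is not a singleton. The remaining terms produce at most $2^{-cN}$, where $c=\frac12\wedge(1-\beta)$. From level $N$ onwards, the partitions are determined by the roots. There are thus only polynomially many sequences for each $N$, and the sum converges. ∎

## 5 The main convergence theorem

In this section we take Theorem 6.1 for granted. For a random real function $\tau$ on $D$ and an even integer $n$, let $[\tau]_{\gamma,n}$ be the least $A$ such that
$$\Big|\mathbf E\prod_{i=1}^n\tau(a_i)\Big|\le A^n\prod_{i=1}^nr_i^{-\gamma}$$
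for all distinct $a_1,\dots,a_n\in D$.

### 5.1 From correlations to multilinear forms

**Proposition 5.1.** *Let $n\ge1/\delta$ be even, and suppose that $\|\tau\|_{L^\infty(D)}$ has moments of all orders. Then, for every dyadic $K$,*
$$\mathbf E\|\tau\|_{(3)}\lesssim[\tau]_{\beta/2,n},\qquad\mathbf E\|\tau\|_{(2)}\lesssim K^{17\delta}[\tau]_{\beta,n}+K^{-1/4}\,\mathbf E\|\tau\|_{L^{10}}.$$

*Proof.* Expand the $n$th moment of $P_{\le K}\tau(t,x)$ and rescale space by $K$. For $\gamma\le\beta$, Lemma 4.3 with $d=3$ bounds this moment by $O(K^{n\gamma}[\tau]^n_{\gamma,n}\langle x\rangle^{-4n})$. The decay in $x$ comes from the compact support of $\tau$. Hence
$$\mathbf E\|P_{\le K}\tau\|_{L^r}\lesssim K^\gamma[\tau]_{\gamma,n},\qquad1\le r\le n.\tag{5.1}$$
Below, the functions $w_i$ lie in the unit ball of $\mathcal X$.

*The trilinear form.* The difference $\prod_iP_{\le K}w_i-\prod_iP_{\le K/2}w_i$ is a sum of three products. Each has one factor $P_Kw_i$, two factors bounded in $L^p$, and spatial frequencies at most $6K$.

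Define $r$ by $\frac1r=1-\frac1n-\frac2p$. Interpolation between $L^2$ and $L^p$ gives $\|P_Kw_i\|_{L^r}\lesssim K^{-\frac12+6\delta}$. Therefore
$$\|\tau\|_{(3)}\lesssim\sum_KK^{-\frac12+6\delta}\|P_{\le8K}\tau\|_{L^n}.$$
Since $\frac\beta2+6\delta<\frac12$, the first claim follows from (5.1).

*The bilinear form.* Split each $w_i$ into three pieces:

- the piece $(1-P_{\le K})w_i$;
- the part of $P_{\le K}w_i$ with $\big||\omega|-|\xi|\big|>K^3$;
- the remaining part, which we call $w_i^\circ$.

Recall that $\mathcal X\subset L^{5/2}$. Terms containing a piece of the first kind are $O(K^{-1/4}\|\tau\|_{L^{10}})$. The other terms containing a piece of the second kind are $O(K^{-\frac32+3\delta}\|P_{\le8K}\tau\|_{L^{10}})$, and by (5.1) this has expectation $O([\tau]_{\beta,n})$.

It remains to estimate $\int\tau w_1^\circ w_2^\circ$. For $J\le2K$ we have
$$\|P_Jw_i^\circ\|_{0,\frac12+\delta}\lesssim K^{6\delta}J^{-\frac12+\delta}.$$
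Let $A_{J,J'}$ be the norm of $Q_{J}^{1/2}\tau\,Q_{J'}^{1/2}$ on $L^2$. By (4.2),
$$\Big|\int\tau w_1^\circ w_2^\circ\Big|\lesssim K^{12\delta}\sum_{J,J'\le2K}(JJ')^{-\frac12+\delta}A_{J,J'}.\tag{5.2}$$

The operators $\mathbf 1_DQ_J^{1/2}$ are Hilbert–Schmidt, so
$$A_{J,J'}^n\le\operatorname{tr}\,(Q_J\tau Q_{J'}\tau)^{n/2}=\int_{D^n}\prod_{i=1}^n\tau(a_i)\,Q_{J_i}(a_i-a_{i+1})\,da .$$
Here $a_{n+1}=a_1$, and $J_i$ alternates between $J$ and $J'$.

Take the expectation and bound the last kernel by $O(K^3)$. By (4.4), the other kernels divided by $J_i$ satisfy the hypothesis of Lemma 4.3 with $d=2$. So does Lebesgue measure on $D$, which we use for $a_1$. Since $\beta<1$, we obtain
$$\mathbf EA_{J,J'}\lesssim K^{3/n}(JJ')^{1/2}[\tau]_{\beta,n}.$$
Inserting this into (5.2) gives $O(K^{17\delta}[\tau]_{\beta,n})$. ∎

### 5.2 Convergence of the data

Let $\Xi_\varepsilon=(\tau_1^\varepsilon,\tau_2^\varepsilon,\tau_3^\varepsilon,\Lambda_\varepsilon)$. A bar over any of these objects means that every $W^m_\varepsilon$ in its definition is replaced by $\bar W^m_\varepsilon$.

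**Theorem 5.2.** *There is a random datum $\Xi$, depending only on $z$, $\lambda$ and $L$, such that*
$$\mathbf E\|\Xi_\varepsilon-\Xi\|_{\mathcal M}\lesssim\varepsilon^{\kappa/2}.$$

*Proof.* Let $V_\varepsilon=W^m_\varepsilon\Lambda_\varepsilon^j$, with $m\in\{1,2\}$ and $j\in\{0,1,2\}$. Its $n$-point function is an integral of a correlation with $n$ roots of weight $m$ and $nj$ leaves. By Theorem 6.1 and Lemma 4.4, for every even $n$,
$$[V_\varepsilon]_{m\beta/2,n}\lesssim1,\qquad\sup_{a\in D}\mathbf E\,\Lambda_\varepsilon(a)^n\lesssim1.\tag{5.3}$$
For the second bound, enlarge $\Omega$ by adding a single root of weight one at $a$.

Now let $\eta/2\le\varepsilon\le\eta$, and let $\Theta$ be either $V_\eta-\bar V_\eta$ or $\bar V_\varepsilon-\bar V_\eta$. By telescoping, $\Theta$ is a sum of products in which exactly one factor $W$ is replaced by a difference. Every term in its $n$-point function therefore has $n$ marked points, in the sense of Theorem 6.1. It follows that
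$$[\Theta]_{m\beta/2,n}\lesssim\eta^\kappa.$$
In the same way, the corresponding differences of $\Lambda$ have expected $L^q(D)$ norm $O(\eta^\kappa)$.

For $\tau_3$, the first bound of Proposition 5.1 gives $\mathbf E\|\Theta\|_{(3)}\lesssim\eta^\kappa$.

For $\tau_1$ and $\tau_2$, we also use the crude estimate $\mathbf E\|\Theta\|_{L^{10}}\lesssim\eta^{-(m+3j)\sigma}\le\eta^{-4}$. The second bound of Proposition 5.1, with $K\asymp\eta^{-20}$, gives
$$\mathbf E\|\Theta\|_{(2)}\lesssim\eta^{\kappa-340\delta}+\eta\lesssim\eta^{\kappa/2}.$$

Thus both $\Xi_\eta-\bar\Xi_\eta$ and $\bar\Xi_\varepsilon-\bar\Xi_\eta$ have expected norm $O(\eta^{\kappa/2})$. Summing over dyadic scales proves convergence.

The datum $\bar\Xi_\varepsilon$ depends on $F$ only through $\lambda$. The limit does not depend on $\rho$, since the two scales may use different mollifiers. ∎

### 5.3 Uniform bounds on light cones

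The next result is needed to remove the cutoff in the nonlinearity. Note that the trivial bound in (5.5) would be of order $\varepsilon^{-2\sigma}$.

**Proposition 5.3.** *Let $\theta>0$. With probability tending to one as $\varepsilon\to0$,*
$$\sup_D\big(|Z_\varepsilon|+|\Lambda_\varepsilon|+|\mathcal I(W^2_\varepsilon\Lambda_\varepsilon)|\big)\le\varepsilon^{-\theta},\tag{5.4}$$
$$\|\mathcal I(W^2_\varepsilon y)\|_{L^\infty(D)}\le\varepsilon^{-\sigma-\theta}\|y\|_{\mathcal Y}\qquad\text{for all }y\in\mathcal Y.\tag{5.5}$$

*Proof.* By Kolmogorov's criterion, with probability tending to one the $C^1(D)$ norms of $Z_\varepsilon$ and $W^m_\varepsilon$ are at most a fixed power of $1/\varepsilon$. Kirchhoff's formula shows that $\mathcal I$ maps bounded functions that are Lipschitz in space to Lipschitz functions on $D$.

It therefore suffices to check (5.4) on a net whose size is polynomial in $1/\varepsilon$. At each point, the three functions have bounded moments of all orders. For the third function, this follows from (5.3), (2.1) and Lemma 4.3 with $d=2$. Markov's inequality and a union bound now give (5.4).

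For (5.5), let $\|y\|_{\mathcal Y}=1$ and write $y=\sum_KP_Ky$. By (5.4), we may assume that $\|W^2_\varepsilon\|_{L^\infty}\le1/\varepsilon$. Lemma 4.2 then shows that the frequencies $K>\varepsilon^{-4/\delta}$ contribute $O(1)$.

For the other frequencies, $\mathcal I(W^2_\varepsilon P_Ky)$ has a Lipschitz constant polynomial in $1/\varepsilon$, uniformly in $y$. We may again restrict to a net. By (4.2) and the Cauchy–Schwarz inequality,
$$|\mathcal I(W^2_\varepsilon P_Ky)(a)|^2\lesssim K^{-2\delta}H_K(a),$$
where
$$H_K(a)=\iint\frac{Q_K(b-b')}K\,W^2_\varepsilon(b)\,W^2_\varepsilon(b')\,G_a(db)\,G_a(db')\ge0 .$$
It remains to show that $\mathbf EH_K(a)^n\lesssim\varepsilon^{-2n\sigma}$ for every $n$.

Let $\ell$, $\ell_1$ and $\ell_2$ be the spatial distances from $a$ to $b$, from $a$ to $b'$, and from $b$ to $b'$. For fixed $b$, parametrise the spatial position of $b'$ by $\ell_1$, $\ell_2$ and an azimuthal angle $\varphi$. The volume element is
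$$\ell^{-1}\ell_1\ell_2\,d\ell_1\,d\ell_2\,d\varphi .$$
The times of $b$ and $b'$ differ by $\ell_1-\ell$. Hence (4.3) gives
$$\ell\,\frac{|Q_K(b-b')|}K\,G_a(db')\lesssim\sum_\pm\frac{K\,d\ell_2\,d\ell_1\,d\varphi}{\langle K(\ell_2\pm(\ell_1-\ell))\rangle^2}.$$

Integrating first in $\ell_2$, we see that this measure gives mass $O(1\wedge r)$ to balls of radius $r$. The same is true of $\ell^{-1}G_a(db)$.

We now apply Theorem 6.1(iii) to the $2n$ points in $\mathbf EH_K(a)^n$. Since $2\sigma<1$, Lemma 4.3 with $d=1$ and $\gamma=\sigma$ gives the required bound. ∎

### 5.4 Identification of the limit

*Proof of Theorem 1.3.* Let $T_*$ be the supremum of the times $T\le L$ for which (3.2), with the datum $\Xi$, has a solution on $[0,T]$. By Theorem 3.2 and causality, $T_*>0$ and these solutions agree on their common time intervals. We set $v=y-\Lambda$.

It suffices to show that every sequence $\varepsilon\to0$ has a subsequence along which the conclusion holds almost surely.

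*Choice of the subsequence.* Let $h$ have polynomial growth. Its Hermite expansion gives
$$|\operatorname{Cov}(h(Z_\varepsilon(a)),h(Z_\varepsilon(b)))|\lesssim|\mathbf EZ_\varepsilon(a)Z_\varepsilon(b)| .$$
By Lemma 4.1, it follows that $\int_D\psi\,h(Z_\varepsilon)\to\int h\,d\mu\int_D\psi$ in probability, for every bounded $\psi$.

Together with Theorem 5.2 and Proposition 5.3, this provides a subsequence along which, almost surely:

- $\Xi_\varepsilon\to\Xi$ in $\mathcal M$;
- $Z_\varepsilon$ is bounded in $L^r(D)$ for every $r<\infty$;
- $F'''(Z_\varepsilon)\to6\lambda$ weakly in $L^2(D)$;
- for every $\theta>0$, the bounds (5.4) and (5.5) eventually hold.

We fix such a realisation, and allow constants to depend on it.

*The truncated equation.* Choose $M\ge1$ with $|F'''(s)|+|F''''(s)|\lesssim(1+|s|)^M$, and set
$$\nu=\frac{\sigma\delta}{16(M+1)}.$$
For real $w$, let $\hat w$ be the nearest point to $w$ in $[-\varepsilon^{-\sigma-\nu},\varepsilon^{-\sigma-\nu}]$. Define $\tilde R_\varepsilon(w)=R_\varepsilon(\hat w)$. We check that this sequence is admissible.

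We have
$$R_\varepsilon'(w)=w^2\int_0^1(1-\theta)F'''(Z_\varepsilon+\theta\varepsilon^\sigma w)\,d\theta .$$
Writing $s=|w|+|w'|$, it follows that
$$|\tilde R_\varepsilon(w)-\tilde R_\varepsilon(w')|\lesssim\mathfrak m\,s^2\,|w-w'|,\qquad\mathfrak m=\big(1+|Z_\varepsilon|+(\varepsilon^\sigma s\wedge\varepsilon^{-\nu})\big)^M .$$
The choice of $\nu$ ensures that $(\varepsilon^\sigma s\wedge\varepsilon^{-\nu})^{16M/\delta}\le s$. Thus $\mathfrak m$ is bounded in $L^{16/\delta}(D)$ whenever $w,w'$ are bounded in $L^q(D)$. The estimate (3.3) now follows from (3.1).

If $w$ is a bounded function, then
$$\tilde R_\varepsilon(w)=\tfrac16F'''(Z_\varepsilon)\,w^3+O\big(\varepsilon^\sigma(1+|Z_\varepsilon|)^M\big).$$
This converges to $\lambda w^3$ weakly in $L^2(D)$, and hence strongly in $\mathcal X'$ by Proposition 3.1(d). Density and (3.3) extend the convergence to every $w\in L^q(D)$.

By Theorem 3.2, equation (2.2) with $\tilde R_\varepsilon$ in place of $R_\varepsilon$ has a solution $y_\varepsilon$ on $[0,T]$ for small $\varepsilon$. Moreover $y_\varepsilon\to y$ in $\mathcal Y$. Consequently $v_\varepsilon=y_\varepsilon-\Lambda_\varepsilon$ converges to $v$ in $L^q(D_T)$, where $q>4$.

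*Removal of the truncation.* On $D_T$ we have
$$v_\varepsilon=-\Lambda_\varepsilon+3\mathcal I(W^2_\varepsilon\Lambda_\varepsilon)-3\mathcal I(W^2_\varepsilon y_\varepsilon)-3\mathcal I(W^1_\varepsilon v_\varepsilon^2)-\mathcal I\tilde R_\varepsilon(v_\varepsilon).$$
The first three terms are bounded by $\varepsilon^{-\sigma-o(1)}$, by (5.4) and (5.5).

For the last two terms, (5.4) and Lemma 4.2 give
$$|W^1_\varepsilon|\le\varepsilon^{-\sigma-o(1)},\qquad\mathcal I(\mathbf 1_D|v_\varepsilon|^{2+\delta})\le\varepsilon^{-o(1)}.$$
Since $(M+1)\nu\le\sigma\delta$, we also have
$$|\tilde R_\varepsilon(w)|\lesssim\varepsilon^{-M\nu}|\hat w|^3\le\varepsilon^{-M\nu-(\sigma+\nu)(1-\delta)}|w|^{2+\delta}\le\varepsilon^{-\sigma}|w|^{2+\delta}.$$
As $\mathcal I$ has a positive kernel, we conclude that $|v_\varepsilon|\le\varepsilon^{-\sigma-o(1)}$ almost everywhere on $D_T$. For small $\varepsilon$ this is below $\varepsilon^{-\sigma-\nu}$, so the truncation has no effect.

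Thus $z_\varepsilon+v_\varepsilon$ is a bounded solution of the integral form of (1.3) on $D_T$. To see that it is smooth, modify $F$ outside the range of $\varepsilon^\sigma(z_\varepsilon+v_\varepsilon)$ so that it has compact support. The modified equation has a global smooth solution. By Kirchhoff's formula and Gronwall's lemma, that solution agrees with $z_\varepsilon+v_\varepsilon$ on $D_T$. ∎

**Remark 5.4.** The proof also applies to the damped stochastic equation
$$(\partial_t+1)^2u-\Delta u+\varepsilon^{-3\sigma}F(\varepsilon^\sigma u)=\rho_\varepsilon*\zeta .$$
Here $\zeta$ is Gaussian and white in time, and its spatial spectral density is $4(1+|\xi|^2)$ times that of $z(0)$. We take $z_\varepsilon$ to be the stationary solution of the linear equation, and start $u$ from its data.

The one-point law $\mu$ is unchanged, and $\mathcal I$ becomes $e^{-t}\mathcal Ie^t$. The covariance becomes
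$$e^{-|t|}\Big(C(t,x)+\int_0^{|t|}C(s,x)\,ds\Big),$$
which still satisfies (4.1) on bounded sets. The solutions are now smooth in space and $C^1$ in time. Nothing else changes.

## 6 A general pointwise bound

### 6.1 The statement

Let $a_1,\dots,a_n\in D$ be distinct points with weights $m_i\in\{1,2,3\}$, and let $\Omega$ be given by (4.5). Let $A\subset\{1,\dots,n\}$ be a set of *marked* indices.

**Theorem 6.1.**

(i) *Suppose that $U_i\in\{W^{m_i}_\varepsilon,\bar W^{m_i}_\varepsilon\}$ for $i\notin A$, and that $U_i=W^{m_i}_\varepsilon-\bar W^{m_i}_\varepsilon$ for $i\in A$. Then*
$$\Big|\mathbf E\prod_iU_i(a_i)\Big|\lesssim\varepsilon^{\kappa|A|}\,\Omega .$$

(ii) *Let $\varepsilon\le\eta\le1$, possibly with different mollifiers. Suppose that $U_i\in\{\bar W^{m_i}_\varepsilon,\bar W^{m_i}_\eta\}$ for $i\notin A$, and that $U_i=\bar W^{m_i}_\varepsilon-\bar W^{m_i}_\eta$ for $i\in A$. Then*
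$$\Big|\mathbf E\prod_iU_i(a_i)\Big|\lesssim\eta^{\kappa|A|}\,\Omega .$$

(iii) *One has*
$$\Big|\mathbf E\prod_iW^2_\varepsilon(a_i)\Big|\lesssim\prod_i(\varepsilon r_i)^{-\sigma}.$$

### 6.2 Interpolation of covariances

By a *graph* we mean a multigraph on $\{1,\dots,n\}$ without loops. For a set $S$ of vertices, $\operatorname{out}(S)$ denotes the number of edges with exactly one endpoint in $S$.

The next proof interpolates covariances in the manner of cluster expansions [GJ87, Chapter 18].

**Proposition 6.2.** *Let $(Y_i)$ be a centred Gaussian vector with marginals $\mu$ and covariances $\varrho_{ij}$. Let $g_i$ be smooth functions whose derivatives all grow at most polynomially. Suppose that, for integers $o_i\ge1$, the function $g_i$ has the parity of $o_i$, and that $\int g_i^{(l)}d\mu=0$ for all $l<o_i$. Then*
$$\Big|\mathbf E\prod_ig_i(Y_i)\Big|\le C\sum_\Gamma\prod_{e\in\Gamma}|\varrho_e| .$$
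*The constant $C$ and the finite family of graphs do not depend on the covariances. Each graph in the family has two properties:*

- *$\operatorname{out}(\{i\})\ge o_i$ for every $i$;*
- *$\operatorname{out}(S)\ge1$ whenever $\sum_{i\in S}o_i$ is odd.*

*Proof.* Let $\mathcal S$ consist of the singletons and of all sets $S$ for which $\sum_{i\in S}o_i$ is odd. Put $o_{\{i\}}=o_i$, and $o_S=1$ for the other sets in $\mathcal S$.

For $s\in[0,1]^{\mathcal S}$, let $Y^s$ be the centred Gaussian vector with covariances
$$\varrho_{ij}(s)=\varrho_{ij}\prod_{S\text{ separates }i\text{ and }j}s_S .$$
This matrix is positive semidefinite. Indeed, each parameter forms a convex combination of a covariance matrix and one of its block-diagonal parts. Define
$$\Psi(s)=\mathbf E\prod_ig_i(Y_i^s).$$

Gaussian integration by parts gives, for smooth $H$ with polynomially bounded derivatives,
$$\partial_{s_S}\mathbf EH(Y^s)=\sum_{i<j}\partial_{s_S}\varrho_{ij}(s)\;\mathbf E\,\partial_i\partial_jH(Y^s).$$
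By induction, for every multi-index $\alpha$, the derivative $\partial^\alpha\Psi$ is a finite linear combination of terms
$$\prod_{e\in\Gamma}\varrho_e\ \prod_{S\in\mathcal S}s_S^{\operatorname{out}(S)-\alpha_S}\ \ \mathbf E\prod_ig_i^{(\deg i)}(Y^s_i),\tag{6.1}$$
with $\operatorname{out}(S)\ge\alpha_S$ for all $S$. To see the induction step, note that a derivative in $s_S$ either lowers a positive power of $s_S$ or adds an edge leaving $S$. The expectations in (6.1) are uniformly bounded, by Hölder's inequality.

On the face $s_S=0$, the variables indexed by $S$ are independent of the others. There are two cases.

- If $\sum_{i\in S}o_i$ is odd, then $\prod_{i\in S}g_i$ is an odd function of a centred Gaussian vector. Hence $\Psi$ vanishes on this face.
- If $S=\{i\}$, then every term of $\partial_{s_S}^l\Psi$ on this face contains the factor $\int g_i^{(l)}d\mu$. This factor vanishes for $l<o_i$.

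Thus $\Psi$ vanishes to order $o_S$ on each face $s_S=0$. Applying Taylor's formula in each variable in turn, we get
$$|\Psi(1,\dots,1)|\le\sup_s|\partial^o\Psi(s)|.$$
The claim follows from (6.1) with $\alpha=o$. ∎

### 6.3 Proof of Theorem 6.1

Let $\Omega_0$ be the product (4.5) with $2\sigma$ in place of $\beta$. A set with $|S|\ge2$ satisfies $|S|\le3\lfloor m(S)/2\rfloor$. Since $\beta=2\sigma+3\kappa$, this implies
$$\Omega_0\prod_ir_i^{-\kappa}\lesssim\Omega .\tag{6.2}$$

*Part (i).* We have $U_i=\varepsilon^{-m_i\sigma}g_i(Z_\varepsilon)$ for a fixed function $g_i$. Proposition 6.2 applies with $o_i=m_i$ for $i\notin A$, and with $o_i=m_i+2$ for $i\in A$. Fix one of the resulting graphs $\Gamma$.

Let $\mathcal K=\{k\ge0:2^{-k}\ge\varepsilon\}$, so that $2^{|\mathcal K|}\asymp1/\varepsilon$. Consider an edge $e$ of length $d$. By Lemma 4.1,
$$|\varrho_e|\lesssim(1+d/\varepsilon)^{-2\sigma}\lesssim2^{-2\sigma N_e},$$
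where $N_e$ is the number of levels $k\in\mathcal K$ at which $e$ joins two different clusters. At each such level the edge leaves exactly two clusters. Therefore
$$\varepsilon^{-\sigma\sum_im_i}\prod_{e\in\Gamma}|\varrho_e|\lesssim\prod_{k\in\mathcal K}\ \prod_{S\in\mathcal C_k}2^{\sigma(m(S)-\operatorname{out}(S))}.$$

By the two properties of $\Gamma$, the quantity $m(S)-\operatorname{out}(S)$ is:

- at most $2\lfloor m(S)/2\rfloor$ for every cluster;
- at most $0$ for a singleton;
- at most $-2$ for a marked singleton.

The index $i$ is a singleton whenever $2^{-k}<r_i$. The right-hand side is thus at most a constant times
$$\Omega_0\prod_{i\in A}(1\wedge\varepsilon/r_i)^{2\sigma}\le\Omega_0\prod_{i\in A}(\varepsilon/r_i)^\kappa ,$$
and (6.2) gives (i).

*Part (ii).* We have
$${:}z_\varepsilon^m{:}-{:}z_\eta^m{:}=\sum_{j=0}^{m-1}{:}(z_\varepsilon-z_\eta)\,z_\varepsilon^j\,z_\eta^{m-1-j}{:}\,.$$
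Wick's theorem expresses the expectation as a sum over graphs in which vertex $i$ has degree exactly $m_i$. At each marked vertex, one half-edge carries $z_\varepsilon-z_\eta$.

By Lemma 4.1, an edge of length $d$ contributes $O(d^{-2\sigma})$. If it has one or two such half-edges, it gains a further factor $(1\wedge\eta/d)^{2\kappa}$. In total, these gains are at most $\prod_{i\in A}(\eta/r_i)^\kappa$.

An edge with $d\le2^{-k}$ lies inside a cluster of level $k$. A cluster $S$ contains at most $\lfloor m(S)/2\rfloor$ edges, and a singleton contains none. The product of the factors $d^{-2\sigma}$ is therefore $O(\Omega_0)$, and (6.2) gives (ii).

*Part (iii).* Apply Proposition 6.2 with $g_i=F'/3$ and $o_i=2$. Every vertex of every resulting graph meets an edge, and Lemma 4.1 gives
$$|\varrho_{ij}|\lesssim(1\wedge\varepsilon/r_i)^\sigma(1\wedge\varepsilon/r_j)^\sigma .$$
The expectation is therefore at most a constant times $\varepsilon^{-2n\sigma}\prod_i(\varepsilon/r_i)^\sigma$, which is the claimed bound. ∎
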